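# Holonomic analytic sets with many algebraic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a holomorphic function on a smooth algebraic variety which satisfies a holonomic system of linear differential equations over $\overline{\mathbb Q}$. We prove that $F$ vanishes identically on the Zariski closure of its algebraic zeros of bounded degree. In contrast with the Bombieri–Schneider–Lang criterion, nothing is assumed about the derivatives of $F$ at these points. In contrast with the Siegel–Shidlovskii theorem, $F$ need not be an $E$-function. On a curve over a number field $K$ we obtain an explicit bound: the values of a single-valued solution of a system of rank $n$, of order $\rho$ and with independent entries, satisfy in total at most $n(n-1)\rho[K:\mathbb Q]$ independent linear relations at the $K$-rational points. In particular, a transcendental entire solution of a linear differential equation over $\overline{\mathbb Q}(z)$ is irrational at all but finitely many rational points.

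*Mathematics Subject Classification:* 11J81, 11J91, 11J72, 14G05.

## 1 Introduction

The Schneider–Lang theorem [La] concerns meromorphic functions of finite order, two of them algebraically independent, which solve a system of differential equations over a number field $K$. It says that there are finitely many points at which *all* of them take values in $K$. Bombieri [Bom] extended it to $\mathbb C^m$. Gasbarri [Ga1] extended it to affine and conformally parabolic varieties, and replaced the differential equation by a local arithmetic condition, that of an $LG$-germ; see also Herblot [He].

In all these statements the whole germ of the analytic subvariety at each point must be defined over $\overline{\mathbb Q}$. For a solution of a second order equation they bound the number of $x\in K$ with both $f(x)$ and $f'(x)$ in $K$. They do not bound the number of $x\in K$ with $f(x)\in K$.

The Siegel–Shidlovskii theorem, refined by Beukers [Beu], does control every single relation among values, but only for $E$-functions. Its geometric versions [Be], [Ga2] again start from points at which the whole germ is algebraic. Point counting [PW], [Bi] needs no such hypothesis, but gives bounds which grow with the height.

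We show that, for linear equations, the hypothesis on the germs can be removed.

Number fields are subfields of $\overline{\mathbb Q}\subset\mathbb C$. A *Floquet* function, vector or section is a multivalued holomorphic one whose branches are nonzero constant multiples of one another. Its zero set is well defined, and single-valued functions are the main example. A Floquet function on a smooth variety $X$ is *$D$-finite over $\overline{\mathbb Q}$* if it spans, together with its iterated derivatives, a finite dimensional vector space over $\overline{\mathbb Q}(X)$. The singularities of the equations may be irregular, and the initial values are arbitrary complex numbers.

**1.1 Theorem.** *Let $X$ be a smooth geometrically irreducible variety over a number field $K$. Let $F$ be a Floquet function on $X(\mathbb C)$ which is $D$-finite over $\overline{\mathbb Q}$. For every $d$, the function $F$ vanishes identically on the Zariski closure of*
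$$\{x\in X(\overline{\mathbb Q})\ :\ F(x)=0,\ [K(x):K]\le d\}.$$
*If $F\ne0$ and $X\subset\mathbb A^M$ is closed, there is a constant $c$ such that, for every finite extension $K'/K$, the zeros of $F$ in $X(K')$ lie on a hypersurface of degree at most $c[K':K]$ not containing $X$.*

Thus the points of bounded degree on an analytic set defined by such functions lie on finitely many algebraic subvarieties contained in that set.

On curves we can be more precise. Let $C$ be a smooth geometrically connected affine curve over $K$, and $A$ an $n\times n$ matrix of regular $1$-forms on $C$ defined over $K$. Let $Y=(f_1,\dots,f_n)\neq0$ be a Floquet solution of $dY=AY$. Let $\rho$ be the sum of its orders of growth at the points at infinity (see §4). This number is always finite, and for entire functions it is the usual order.

**1.2 Theorem.** *Suppose that $f_1,\dots,f_n$ are linearly independent over $K(C)$. Let $r(x)$ be the dimension of the $K$-span of $f_1(x),\dots,f_n(x)$. Then*
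$$\sum_{x\in C(K)}\bigl(n-r(x)\bigr)\ \le\ n(n-1)\,\rho\,[K:\mathbb Q].$$

For $n=2$ this is essentially the Schneider–Lang theorem for $f_1/f_2$. For $n\ge3$, to my knowledge, even the finiteness of the sum is new. The factor $n(n-1)$ cannot be replaced by less than half of it. Indeed, the functions $f_l=e^{lz-l^2}$ satisfy $f_l(l+l')=f_{l'}(l+l')$, so that the sum is at least $\binom n2$ with $\rho=1$ and $K=\mathbb Q$.

Now drop the independence hypothesis, and let $N$ be the transcendence degree over $\overline{\mathbb Q}(C)$ of the ratios of the $f_l$. A *relation at* $x\in C(\overline{\mathbb Q})$ is a homogeneous $Q\in\overline{\mathbb Q}[X_1,\dots,X_n]$ with $Q(Y(x))=0$. Call it *functional* if it is the specialization at $x$ of a homogeneous polynomial over $\overline{\mathbb Q}[C]$ which vanishes identically on $Y$.

**1.3 Theorem.** *There is a constant $c$ with the following property. For all $d,\delta\ge1$, at most $c\,(d\delta)^N$ points $x\in C(\overline{\mathbb Q})$ carry a non-functional relation $Q$ with $\deg Q\le\delta$ and $[K(x,Q):K]\le d$.*

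So Beukers' lifting theorem holds for arbitrary systems, up to finitely many points for each bound on the degrees.

The functions $\sin\pi z$ and $2^z$ show that we can allow neither transcendental coefficients in the equation nor nonlinear equations over $\mathbb Q$. We do not remove the bound on $d$. As with the Schneider–Lang theorem, our results therefore do not decide transcendence at an individual point.

The proof uses an interpolation determinant in the sense of Laurent [Lau]. Bertrand [Be] used one to prove the Siegel–Shidlovskii theorem, with the gain coming from the origin. Here there is no distinguished point. At each of $k$ points we take the jets of *all* solutions whose initial values satisfy the given relations. These jets are algebraic, and their denominators cost an amount linear in $k$. One transcendental combination of them at each point continues to the same global solution, which yields a gain quadratic in $k$.

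The zero lemma of §2 is a variant of that of Bertrand and Beukers [BB]. We phrase it through semistability, as Faltings and Wüstholz [FW] do for filtered vector spaces. In §3 we treat the finite places. In §4 we treat the infinite places, using the Evans kernel as in [Ga1], and prove Theorems 1.2 and 1.3. In §5 we reduce Theorem 1.1 to curves.

OpenAI has recently announced a proof of Schanuel's conjecture and a theorem on relations among periods [OA], whose statement I know through [Di]. These concern the exponential function and systems of geometric origin. They are not used here.

### Applications

**1.4 Corollary.** *Let $f$ be a meromorphic function on $\mathbb C$, not rational, which satisfies a linear differential equation over $\overline{\mathbb Q}(z)$. Let $\xi_1,\dots,\xi_s\in\mathbb C$ and $d\ge1$. There are only finitely many $x$ such that $f(x)=\sum y_i\xi_i$ for some $y_i$ with $[\mathbb Q(x,y_1,\dots,y_s):\mathbb Q]\le d$.*

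*Proof.* Apply Theorem 1.1 to $f(x)-\sum y_i\xi_i$, away from the singular points of the equation. If infinitely many $x$ occur, this function vanishes on an algebraic curve dominating the $x$-line. Then $f$ is algebraic, hence rational. ∎

In the same way, if $f$ and $g$ are two such functions, the solutions of bounded degree of $f(x)=g(y)$ lie, up to finitely many, on finitely many algebraic curves along which the equation holds identically.

**1.5 Corollary.** *Let $p\in K[z]$ have odd degree $q$, and let $y\neq0$ be any solution of $y''=py$. Then $1,y(x),y'(x)$ are linearly independent over $K$ for all $x\in K$, with at most $3(q+2)[K:\mathbb Q]$ exceptions.*

*Proof.* The order of $y$ is $(q+2)/2$. Since $q$ is odd, $u'+u^2=p$ has no rational solution. Hence $y,y'$ span a simple differential module of rank two over $\mathbb C(z)$, which cannot contain $1$. Apply Theorem 1.2 to $(1,y,y')$. ∎

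Gasbarri [Ga1, §1] proved that a global horizontal section is algebraic over the Zariski closure of the set where it is $K$-rational. We can replace the section by a subbundle.

**1.6 Corollary.** *Let $E$ be a vector bundle with an integrable algebraic connection on a smooth variety over $K$, and let $\mathcal A\subset E(\mathbb C)$ be a horizontal analytic subbundle. The Zariski closure in $E$ of the points of $\mathcal A$ of degree at most $d$ is contained in $\mathcal A$.*

*Proof.* The question is Zariski local on the base, so we may assume that $E$ is a trivial bundle. A horizontal generator $\lambda$ of $\det\mathcal A$ is a Floquet section of an exterior power of $E$. The coordinates of $v\wedge\lambda(x)$ are $D$-finite Floquet functions of $(x,v)$, and $\mathcal A$ is their common zero set. Apply Theorem 1.1. ∎

## 2 The general interpolation setting

Let $C$ be a smooth geometrically connected affine curve over a number field $K$, and let $\overline C$ be its smooth compactification, of genus $g$.

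A *marked connection* consists of:

- a vector bundle $V$ of rank $n\geq 1$ on $C$, with a connection $\nabla$;
- distinct points $x_1,\dots,x_k\in C(K)$;
- $K$-subspaces $R_j\subset V_{x_j}$, of dimensions $r_j$.

Its *slope* is $\mu(V)=\frac1n\sum r_j$. Subconnections are marked by intersection, and quotients by taking images. We call $V$ *semistable* if $\mu(V')\le\mu(V)$ for every nonzero subconnection $V'$ over $K$.

**2.1 Lemma.** *Every marked connection has a nonzero semistable quotient of slope at most $\mu(V)$.*

*Proof.* The slopes of nonzero quotients take finitely many values. Choose a quotient of least slope. Its own nonzero quotients have at least the same slope. Since $\sum r_j$ is additive in exact sequences, its subconnections have at most that slope. ∎

From now until Lemma 4.1 inclusive, $V$ is semistable of slope $\mu$. The integer $T$ tends to infinity, and implied constants are independent of $T$.

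Extend $V$ to a vector bundle $\mathcal V$ on $\overline C$. Choose a nonconstant $z\in K(C)$ whose polar divisor $D$ is supported in $C\setminus\{x_1,\dots,x_k\}$. Since $z_*\mathcal V^\vee$ is a sum of line bundles $\mathcal O(a_i)$ on $\mathbb P^1$, there are sections $w_i$ of $\mathcal V^\vee$ on $\overline C\setminus D$ such that, for every $L$, the space
$$E_L=H^0(\overline C,\mathcal V^\vee(LD))$$
has the basis $z^hw_i$, $0\le h\le L+a_i$.

Let $t_j\in K(C)$ be a local parameter at $x_j$. Fix a basis of $R_j$ and extend each of its elements to a formal horizontal section $y$. For $0\le s<T$ define a linear form on $E_L$ by
$$\ell_{j,y,s}(P)=\text{the coefficient of }t_j^s\text{ in }\langle P,y\rangle .$$

**2.2 Proposition.** *One can choose $L$ with $L\deg D=\mu T+O(1)$ so that these $T\sum r_j$ forms are linearly independent on $E_L$.*

*Proof.* Horizontal sections identify the completion of $\mathcal V$ at $x_j$ with $V_{x_j}[[t_j]]$. Let $\mathcal V_T\supset\mathcal V$ be the bundle which equals $\mathcal V$ away from the $x_j$ and has completion
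$$V_{x_j}[[t_j]]+t_j^{-T}R_j[[t_j]]$$
at $x_j$. This lattice is stable under $t_j\,d/dt_j$. Hence there is an effective divisor $\Sigma$, independent of $T$, with $\nabla\mathcal V_T\subset\mathcal V_T\otimes\Omega^1(\Sigma)$. We may assume that $c=\deg\Omega^1(\Sigma)\geq0$.

Let $\mathcal F_1\subset\dots\subset\mathcal F_b=\mathcal V_T$ be the Harder–Narasimhan filtration of the vector bundle $\mathcal V_T$, with slopes $\nu_1>\dots>\nu_b$. Let $i$ be the first index with $\nu_i-\nu_{i+1}>c$, or $i=b$ if there is none. The $\mathcal O$-linear map
$$\mathcal F_i\to(\mathcal V_T/\mathcal F_i)\otimes\Omega^1(\Sigma)$$
induced by $\nabla$ vanishes, by comparison of slopes. So the generic fibre of $\mathcal F_i$ defines a subconnection $V'$, and
$$\nu_1-nc\ \le\ \frac{\deg\mathcal F_i}{\operatorname{rk}\mathcal F_i}
=\frac{\deg(\mathcal F_i\cap\mathcal V)}{\operatorname{rk}\mathcal F_i}+T\mu(V')\ \le\ \mu T+O(1).$$
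The last step uses semistability, and the fact that the degrees of subsheaves of the fixed bundle $\mathcal V$ are bounded above.

By Serre duality, $H^1(\overline C,\mathcal V_T^\vee(LD))=0$ as soon as $L\deg D>\nu_1+2g-2$. Then $E_L$ surjects onto $\mathcal V^\vee/\mathcal V_T^\vee$. The forms $\ell_{j,y,s}$ are a basis of the dual of this quotient. ∎

Fix such an $L$. Consider the matrix with rows $\ell_{j,y,s}$ and columns $z^hw_i$, and let $\Delta_T\in K^\times$ be a nonzero maximal minor of it.

## 3 Denominators of horizontal germs

Put $v(V)=\sum_j r_j(1-r_j/n)$.

**3.1 Proposition.** *We have*
$$\sum_{\tau:K\hookrightarrow\mathbb C}\log|\tau\Delta_T|\ \ge\ -\tfrac12[K:\mathbb Q]\,v(V)\,T^2\log T-O(T^2).$$

*Proof.* Fix an algebraic frame of $V$ near each $x_j$. Multiplying the $t_j$ and the basis vectors of the $R_j$ by fixed nonzero rational numbers changes the left side by $O(T^2)$. By Eisenstein's theorem on algebraic power series, we may therefore assume the following, for a fixed positive integer $B$:

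- the matrix of $\nabla_{d/dt_j}$ has entries in $O_K[[t_j]]$;
- $Bz$ and the coordinates of the $Bw_i$ lie in $O_K[[t_j]]$;
- the basis of $R_j$ has coordinates in $O_K$.

Let $y_{l,s}$ be the coefficient of $t_j^s$ in the $l$-th coordinate of $y$. Repeated differentiation of the equation $\nabla y=0$ shows that $s!\,y_{l,s}\in O_K$.

Our matrix is a product $\mathbf Y\mathbf P$. The matrix $\mathbf P$ has rows indexed by $(j,l,h)$, with $1\le l\le n$ and $0\le h<T$. Its entry in the column of a basis element $P$ is the coefficient of $t_j^h$ in the $l$-th coordinate of $P$. These entries have a common denominator $B^{O(T)}$.

The matrix $\mathbf Y$ is block diagonal. Its $j$-th block $\mathbf Y_j$ has size $r_jT\times nT$, and its entry in row $(y,s)$ and column $(l,h)$ is $y_{l,s-h}$, taken to be zero if $h>s$. We have
$$\frac{s!}{h!}\,y_{l,s-h}=\binom sh(s-h)!\,y_{l,s-h}\in O_K .$$

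A maximal minor of $\mathbf Y_j$ uses columns with indices $h_0\le\dots\le h_{r_jT-1}$. Each value of $h$ occurs at most $n$ times, so $h_i\ge\lfloor i/n\rfloor$. The minor therefore becomes integral after multiplication by
$$\Pi_j=\prod_{s<T}(s!)^{r_j}\Big/\prod_{i<r_jT}\lfloor i/n\rfloor! .$$
Stirling's formula gives
$$\log\Pi_j=\tfrac12\bigl(r_j-r_j^2/n\bigr)T^2\log T+O(T^2).$$
By the Cauchy–Binet formula, $B^{O(T^2)}\Pi_1\cdots\Pi_k\,\Delta_T$ is a nonzero algebraic integer. Its norm has absolute value at least $1$. ∎

## 4 Rational relations on curves

Fix an embedding of $K$ in $\mathbb C$, and let $Y\ne0$ be a Floquet horizontal section of a connection on $C$. Such a section vanishes nowhere.

Let $t_p$ be a local parameter at $p\in(\overline C\setminus C)(\mathbb C)$. Let $\rho_p$ be the infimum of the $a>0$ such that a branch of $Y$ on a slit disc at $p$ satisfies $\log^+\|Y\|=O(|t_p|^{-a})$ in an algebraic frame. The *order* of $Y$ is $\sum_p\rho_p$. By Gronwall's lemma, $\rho_p\le\nu$ if the connection matrix has a pole of order at most $\nu+1$ at $p$, with $\nu\geq0$.

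We write $a_+=\max(a,0)$.

**4.1 Lemma.** *Suppose that $V$ has a Floquet horizontal section $Y\ne0$ of order less than $\rho'$. Let $J$ be the set of $j$ with $Y(x_j)\in R_j\otimes\mathbb C$. Then*
$$\log|\Delta_T|\ \le\ -\frac{(|J|-\mu)_+^2}{2\rho'}\,T^2\log T+O(T^2).$$
*Without any hypothesis on horizontal sections, $\log|\Delta_T|\le O(T^2)$.*

*Proof.* Give $E_L\otimes\mathbb C$ the hermitian norm for which the $z^hw_i$ are orthonormal. If $\|P\|\le1$, then $P$ is bounded by $e^{O(T)}$ on each fixed compact subset of $\overline C\setminus D$. By Cauchy's inequality, every row has norm at most $e^{O(T)}$. This gives the last assertion.

For $j\in J$, change the basis of $R_j\otimes\mathbb C$ so that a branch of $Y$ is one of the sections $y$. This changes $\log|\Delta_T|$ by $O(T)$. Order the rows $\ell_0,\ell_1,\dots$ so that the $|J|T$ rows attached to $Y$ come first, by increasing $s$. Put $H_i=\bigcap_{i'<i}\ker\ell_{i'}$. Then
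$$|\Delta_T|\le\|\ell_0\wedge\ell_1\wedge\cdots\|=\prod_i\|\ell_i|_{H_i}\| .$$
Since $L\deg D=\mu T+O(1)$, it is enough to prove that, for $i<|J|T$,
$$\log\|\ell_i|_{H_i}\|\le-\frac{i-L\deg D}{\rho'}\log T+O(T).\tag{1}$$
Indeed, we use (1) when $L\deg D<i<|J|T$ and the trivial bound for all other rows, and then sum over $i$.

Choose numbers $\rho'_p>\rho_p$ with sum $\rho'$. For $x\in C(\mathbb C)$ let $e_x$ be a harmonic function on $C\setminus\{x\}$ which behaves like $\log|t_x|$ at $x$ and like $-(\rho'_p/\rho')\log|t_p|$ at each $p$. It exists because the coefficients of the singularities add up to zero. Up to normalization, it is an Evans kernel.

The logarithms of the absolute values of the multipliers of $Y$ define a class in $H^1(C(\mathbb C),\mathbb R)$. Choose a holomorphic form $\omega$ on $C$, with at most simple poles at infinity, whose real part represents this class. To find it, first prescribe the residues and then add a holomorphic form on $\overline C$.

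Let $P\in H_i$ with $\|P\|\le1$. The Floquet function $\Phi=\langle P,Y\rangle$ has poles bounded by $LD$. It vanishes to order at least $m_j$ at $x_j$, where $m_j\le T$ is the number of rows at $x_j$ preceding $\ell_i$. We have $\sum m_j=i$. The function
$$\psi=\log|\Phi|-\operatorname{Re}\!\int\!\omega+L\sum_{q\in D}e_q-\sum_{j\in J}m_je_{x_j},$$
where $D$ is counted with multiplicity, is single-valued and subharmonic on $C(\mathbb C)$, or identically $-\infty$.

On the circle $|t_p|=T^{-1/\rho'_p}$, the first two terms together are at most $O(T)$. Each of the functions $e_x$ occurring in $\psi$ equals $(\log T)/\rho'+O(1)$ there. The maximum principle gives
$$\psi\le-\frac{i-L\deg D}{\rho'}\log T+O(T)$$
on the compact region bounded by these circles. On a fixed small circle around $x_j$ we have $\log|\Phi|=\psi+O(T)$. Cauchy's inequality now gives (1). ∎

We now drop the semistability assumption. The main result of this section is the following inequality.

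**4.2 Theorem.** *Let $V$ be a marked connection over $K$, and let $\mathcal T$ be a set of embeddings of $K$ in $\mathbb C$. For each $\tau\in\mathcal T$, let $Y_\tau$ be a Floquet horizontal section of $V_\tau$ of order at most $\rho$. Suppose that $Y_\tau$ lies in no proper subconnection defined over $K$. Let $k_\tau$ be the number of $j$ with $Y_\tau(\tau x_j)\in R_j\otimes_\tau\mathbb C$. Then:*

(a) $\displaystyle\sum_{\tau\in\mathcal T}\bigl(k_\tau-\mu(V)\bigr)_+^2\le\rho\,[K:\mathbb Q]\sum_jr_j$;

(b) *if $k_\tau=k$ for some $\tau$, then* $\displaystyle\sum_j(n-r_j)\le n(n-1)\rho\,[K:\mathbb Q]$.

*Proof.* Let $V''$ be a quotient given by Lemma 2.1, with rank $n''$, dimensions $r''_j\le r_j$ and slope $\mu''\le\mu(V)$. The image of $Y_\tau$ in $V''_\tau$ is nonzero and has order at most $\rho$. It lies in at least $k_\tau$ of the marked subspaces.

Apply Proposition 3.1 and Lemma 4.1 to $V''$. Divide by $T^2\log T$, and let $T\to\infty$ and then $\rho'\to\rho$. We obtain
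$$\sum_{\tau\in\mathcal T}(k_\tau-\mu'')_+^2\le\rho\,[K:\mathbb Q]\,v(V'').\tag{2}$$
Since $v(V'')\le\sum r_j$, this proves (a).

For (b), note that
$$v(V'')\le(n''-1)\sum_j(1-r''_j/n'')=(n''-1)(k-\mu'').$$
Hence (2) gives $k-\mu(V)\le k-\mu''\le(n-1)\rho[K:\mathbb Q]$. Multiply by $n$. ∎

*Proof of Theorem 1.2.* Take any points $x_1,\dots,x_k\in C(K)$. Let $R_j\subset K^n$ be the smallest subspace whose complexification contains $Y(x_j)$. Its dimension is $r(x_j)$. By linear independence, $Y$ lies in no proper subconnection over $K$. Apply Theorem 4.2(b). ∎

*Proof of Theorem 1.3.* Let $I\subset\overline{\mathbb Q}[C][X_1,\dots,X_n]$ be the ideal generated by the homogeneous polynomials vanishing on $Y$. We may enlarge $K$ so that $I$ is defined over it.

The ideal $I$ is stable under the derivation given by $dX=AX$. So the graded pieces $W_a$ of the quotient ring are vector bundles with connection on $C$. Their ranks $h(a)$ form the Hilbert function of a projective variety of dimension $N$. Thus there are $c_1,c_2>0$ such that, for $a\ge1$,
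$$0\le h(a)-h(a-1)\le c_1a^{N-1},\qquad h(a)\ge c_2a^N .$$

We claim that every fibre ring $\bigoplus_aW_{a,x}$ is a domain. Let $\mathcal M$ be the field of meromorphic functions on $C(\mathbb C)$, and suppose that $f_1\neq0$. The quotient ring embeds in $\mathcal M[s]$ by $X_l\mapsto sf_l/f_1$. A single-valued algebraic function is rational, so $\overline{\mathbb Q}(C)$ is algebraically closed in $\mathcal M(s)$. The generic fibre is therefore geometrically integral, and so are all but finitely many fibres. Parallel transport gives ring isomorphisms between all the complex fibres, which proves the claim.

Evaluation at $Y$ is a Floquet horizontal section $Y_a$ of $V=W_a^\vee$, of order at most $\rho$. By the definition of $I$, it lies in no proper subconnection over $\overline{\mathbb Q}$.

Let $Q$ be a non-functional relation at $x$, with $\deg Q\le\delta\le a$. It is a nonzero element of the fibre ring. The annihilator $R(x,Q)\subset V_x$ of its multiples contains $Y_a(x)$ after extension to $\mathbb C$. By the claim,
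$$\dim R(x,Q)=h(a)-h(a-\deg Q)\le c_1\delta a^{N-1}.$$

Take $k$ distinct points as in the theorem, with one relation at each. Let $K'/K$ be a finite Galois extension over which they are all defined. There are at most $kd$ conjugate pairs $(x,Q)$. Over $K'$, mark each point $x$ that occurs by the sum of the corresponding spaces $R(x,Q)$. The total dimension of this marking is at most $c_1kd\delta a^{N-1}$. Choose $a=c_3d\delta$, with $c_3\geq 2c_1/c_2$ a fixed positive integer. Then $\mu(V)\le k/2$.

The marking is Galois invariant. So we may use $Y_\tau=Y_a$ for each of the $[K':K]$ embeddings $\tau$ of $K'$ over $K$, and then $k_\tau\ge k$. Theorem 4.2(a) gives
$$[K':K]\,k^2/4\le\rho\,[K':\mathbb Q]\,c_1kd\delta a^{N-1}.$$
Thus $k\le4c_1c_3^{N-1}\rho\,[K:\mathbb Q]\,(d\delta)^N$. ∎

## 5 Rational points on higher dimensional zero sets

In dimension $m$, about $e^m$ points lie on a curve of degree about $e^{m-1}$. The bound of Theorem 1.2 is linear in this degree and does not involve the genus. We must only ensure that the functions remain independent on the curve.

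**5.1 Lemma.** *Let $X\subset\mathbb A^M$ be a smooth geometrically irreducible closed subvariety over $K$, of dimension $m\ge2$. Let $Y=(F_1,\dots,F_n)$ be a Floquet solution of an integrable system $dY=AY$, regular on $X$ and defined over $K$. Suppose that the $F_l$ are linearly independent over $\overline{\mathbb Q}(X)$.*

*Let $x_1,\dots,x_k\in X(K)$, $k\geq1$, impose independent conditions on polynomials of degree at most $e$. Then they lie on a smooth geometrically connected closed curve $C\subset X$ over $K$, of degree at most $(e+2)^{m-1}\deg X$, on which the $F_l$ are linearly independent over $\overline{\mathbb Q}(C)$.*

*Proof.* Choose polynomials $p_j$ of degree at most $e$ with $p_j(x_i)=\delta_{ij}$. The polynomials $1-\sum p_j$ and $p_j\cdot(z_l-z_l(x_j))$ cut out $\{x_1,\dots,x_k\}$ as a scheme. Let $I$ be the space of polynomials of degree at most $e+2$ vanishing at these points. It contains the products of the above equations with $1,z_1,\dots,z_M$, so it embeds the complement of the points.

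By Bertini's theorem, for $u$ in a dense open set $U\subset I^{m-1}$, the equations $u=0$ define a smooth irreducible curve $C_u\subset X$ through the $x_j$. Its degree is bounded as required, and these curves cover a dense subset of $X$.

We spread out from the geometric generic fibre. After shrinking $U$, there is an irreducible affine finite étale cover $U'\to U$ over $\overline{\mathbb Q}$ with the following properties. The family $\mathcal C\to U'$ of these curves has a smooth projective compactification, of genus $g$. Its boundary is a disjoint union of sections. These sections and the section $x_1$ have local parameters.

*Step 1: a lower bound for degrees.* Give the trivial bundle $\mathcal O^n$ of row vectors on $\overline C_u$ the connection $q\mapsto dq+qA$. We claim that the degrees of its saturated stable subsheaves are bounded below, locally uniformly in the complex topology, for $u$ in a dense Zariski open subset of $U'$.

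Taking determinants, it suffices to treat saturated stable lines in an exterior power. The degree of such a line is minus the sum of its residues at the boundary. At a boundary section, a local generator $w$ of the line satisfies
$$w'+B_u(t)w=a(t)w,\qquad w(0)\ne0,\qquad a\in t^{-\nu}\mathbb C[[t]].\tag{3}$$
Here $w$ has entries in $\mathbb C[[t]]$, and $B$ has entries in $t^{-\nu}\overline{\mathbb Q}[U'][[t]]$ for a fixed $\nu\ge1$. We must bound the residue of $a$.

For $s\ge0$, let $J_s\subset U'\times\mathbb A^1$ be the set of $(u,c)$ for which (3) has a solution modulo $t^s$ with $\operatorname{res}a=c$. These sets are constructible over $\overline{\mathbb Q}$, and they decrease with $s$.

Fix $\eta\in U'(\mathbb C)$ generic over $\overline{\mathbb Q}$. Since $\mathbb C$ is uncountable, a countable system of constructible conditions is solvable in $\mathbb C$ whenever all its finite subsystems are. So every $c\in\bigcap_sJ_{s,\eta}$ is the residue of an exact solution of (3). By the Jordan–Hölder theorem, a differential module over $\mathbb C((t))$ has finitely many isomorphism classes of rank one submodules. Each class determines the residue modulo $\mathbb Z$. Hence $\bigcap_sJ_{s,\eta}$ is countable.

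Each $J_{s,\eta}$ is finite or cofinite, so one of them is finite. The corresponding $J_s$ is then contained in a hypersurface $G(u,c)=0$. The residues are locally bounded wherever the leading coefficient of $G$ in $c$ is nonzero. This proves the claim.

Take a point of the resulting open set which lies above a $K$-point of $U$, and a small complex neighbourhood of it. The points of this neighbourhood lying above $K$-points form a Zariski dense set $\Xi\subset U'(\overline{\mathbb Q})$. On $\Xi$, the degrees in question are at least $-b$ for a fixed integer $b\geq0$.

*Step 2: relations of bounded degree.* Suppose that the $F_l$ are linearly dependent over $\overline{\mathbb Q}(C_u)$ for every $u\in\Xi$. The relations form a nonzero saturated stable subsheaf of $\mathcal O^n$, of degree at least $-b$. Fix a boundary section $p$. By Riemann–Roch, there is a nonzero relation with coefficients in $H^0(\overline C_u,\mathcal O((b+2g)p))$.

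After shrinking $U'$, there are regular functions $q_i$ on $\mathcal C$ which restrict to a basis of this space on every fibre. So, for each remaining $u\in\Xi$, there are algebraic numbers $c_{il}$, not all zero, such that
$$\sum_{i,l}c_{il}\,q_iF_l=0\quad\text{on }C_u.\tag{4}$$

Near $x_1$, write $Y=\sum_\alpha\xi_\alpha Y_\alpha$. Here the $\xi_\alpha\in\mathbb C$ are linearly independent over $\overline{\mathbb Q}$, and the $Y_\alpha$ are local solutions with algebraic initial values. The $Y_\alpha$ have algebraic Taylor coefficients, so (4) holds for each $Y_\alpha$ separately.

Expanding these identities at $x_1$ gives a homogeneous linear system in the $c_{il}$, with coefficients in $\overline{\mathbb Q}[U']$. It has a nonzero solution at a Zariski dense set of points. Hence all its maximal minors vanish, and it has a nonzero solution over $\overline{\mathbb Q}[U']$. By analytic continuation along the fibres, we obtain
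$$\sum_lg_lF_l=0\quad\text{on }\mathcal C(\mathbb C),\qquad g_l\in\overline{\mathbb Q}[\mathcal C],$$
with, say, $g_1\ne0$.

*Step 3: descent to $X$.* The map $\mathcal C\to X$ is dominant. So there is a subvariety of $\{g_1\ne0\}$, defined over $\overline{\mathbb Q}$, which is finite étale over a dense open subset of $X$. The branches of $Y$ are proportional, so we may sum the relation over the sheets of this cover. This gives $\sum_l\operatorname{Tr}(g_l/g_1)F_l=0$. The first coefficient is the degree of the cover, which contradicts independence over $\overline{\mathbb Q}(X)$.

Hence some $u\in\Xi$ gives the required curve. ∎

**5.2 Proposition.** *The last assertion of Theorem 1.1 holds. In particular, the zeros of a nonzero $D$-finite Floquet function which are rational over a fixed number field are not Zariski dense.*

*Proof.* We may assume that $m=\dim X\ge1$. Choose a basis $F_1=F,F_2,\dots,F_n$, consisting of derivatives of $F$, of the space which $F$ and its derivatives span over $\overline{\mathbb Q}(X)$.

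On a dense open set $X_0=X\setminus\{h=0\}$, the vector $Y=(F_l)$ is a Floquet solution of a system $dY=AY$ without singularities. This system is integrable because the $F_l$ are independent. Embed $X_0$ in $\mathbb A^{M+1}$ using $1/h$. A fixed finite extension of $K$ only changes the constant $c$, so we may assume that everything is defined over $K$.

Write $A=\sum A_i\,dz_i$, where the $A_i$ have polynomial entries of degree less than $c_0$. Let $C\subset X_0$ be a smooth closed curve. Let $\nu_p$ be the largest pole order of the coordinates at a point $p$ at infinity, so that $\sum\nu_p=\deg C$. Then $A$ has a pole of order at most $c_0\nu_p+1$ at $p$. So $Y|_C$ has order at most $c_0\deg C$.

Suppose that no polynomial of degree at most $e$, nonzero on $X_0$, vanishes at all the zeros of $F$ in $X_0(K')$. Then we can choose
$$k\ge\binom{e+m}m\ge\frac{(e+1)(e+2)^{m-1}}{m!}$$
of these zeros imposing independent conditions on such polynomials. Take a curve through them as in Lemma 5.1, or take $C=X_0$ if $m=1$. Each zero contributes at least $1$ to the sum in Theorem 1.2. Therefore
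$$k\le n(n-1)\,c_0\,(e+2)^{m-1}\deg X_0\,[K':\mathbb Q],$$
and so $e+1\le m!\,n(n-1)\,c_0\deg X_0\,[K':\mathbb Q]$.

Thus some polynomial of degree $O([K':K])$, nonzero on $X_0$, vanishes at all these zeros. Clearing denominators and multiplying by $h$ gives the required hypersurface. ∎

The next lemma is standard; compare [Li].

**5.3 Lemma.** *Let $F$ be $D$-finite over $\overline{\mathbb Q}$, and let $Z\subset X$ be an irreducible subvariety over $\overline{\mathbb Q}$. The restriction of $F$ to the smooth locus of $Z$ is $D$-finite over $\overline{\mathbb Q}$.*

*Proof.* Near a general point of $Z$, choose étale coordinates $y_1,\dots,y_m$ in which $Z$ is a coordinate subspace. By induction on the codimension, we may assume that $Z=\{y_m=0\}$.

For each $i<m$, the function $F$ is killed by a nonzero operator $\sum_\nu a_\nu\partial_i^\nu$ with rational coefficients. After multiplication by a power of $y_m$, the $a_\nu$ are generically regular along $Z$ and do not all vanish on it. So $F|_Z$ satisfies a nonzero linear equation in each variable separately. Its derivatives whose order in each variable is less than that of the corresponding equation then span all the others. ∎

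*Proof of Theorem 1.1.* It remains to prove the first assertion. By Lemma 5.3, we may replace $X$ by a smooth affine open subset of a component of the Zariski closure, and enlarge $K$. So assume that the zeros of degree at most $d$ are Zariski dense in $X$, with $\dim X\ge1$. We must show that $F=0$.

There are countably many subvarieties over $\overline{\mathbb Q}$. Hence there is a sequence $x_\nu$ of such zeros of which each proper subvariety contains only finitely many terms. Passing to a subsequence and decreasing $d$, we may assume that all of them have degree exactly $d$.

Let $\mathbf x_\nu\in X^d$ be the tuple of conjugates of $x_\nu$, in any order. Choose a minimal closed subset $Z\subset X^d$ over $\overline{\mathbb Q}$ containing infinitely many $\mathbf x_\nu$. It is irreducible, and these points are dense in it. Every projection $Z\to X$ is dominant, since otherwise the conjugates of a proper subvariety would contain infinitely many $x_\nu$.

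Let $X^{(d)}$ be the quotient, by the symmetric group, of the complement of the diagonals in $X^d$. It is smooth, and
$$G=F(z_1)\cdots F(z_d)$$
is a Floquet function on it. It is $D$-finite, because its derivatives lie in a finite dimensional space over $\overline{\mathbb Q}(X^d)$, which is a finite extension of $\overline{\mathbb Q}(X^{(d)})$.

The images of the $\mathbf x_\nu$ in $X^{(d)}$ are $K$-rational zeros of $G$. By Lemma 5.3 and Proposition 5.2, $G$ vanishes identically on the image of $Z$.

Finally, choose a smooth point of $Z$ at which all the projections are submersions. Near it, one of the factors $F(z_i)$ vanishes identically on $Z$. So $F$ vanishes on an open subset of $X(\mathbb C)$, and $F=0$. ∎

## 6 References

[Be] D. Bertrand, *Le théorème de Siegel–Shidlovsky revisité*, in Number Theory, Analysis and Geometry, Springer (2012), 51–67.

[BB] D. Bertrand and F. Beukers, *Équations différentielles linéaires et majorations de multiplicités*, Ann. Sci. École Norm. Sup. **18** (1985), 181–192.

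[Beu] F. Beukers, *A refined version of the Siegel–Shidlovskii theorem*, Ann. of Math. **163** (2006), 369–379.

[Bi] G. Binyamini, *Point counting for foliations over number fields*, Forum Math. Pi **10** (2022), e6.

[Bom] E. Bombieri, *Algebraic values of meromorphic maps*, Invent. Math. **10** (1970), 267–287.

[Di] B. Diaz, *Odd Ising periods and their algebraic relations*, arXiv:2612.33855.

[FW] G. Faltings and G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. **116** (1994), 109–138.

[Ga1] C. Gasbarri, *Analytic subvarieties with many rational points*, arXiv:0811.3195.

[Ga2] C. Gasbarri, *Horizontal sections of connections on curves and transcendence*, Acta Arith. **158** (2013), 99–128.

[He] M. Herblot, *Algebraic points on meromorphic curves*, arXiv:1204.6336.

[La] S. Lang, *Introduction to transcendental numbers*, Addison–Wesley (1966).

[Lau] M. Laurent, *Sur quelques résultats récents de transcendance*, Astérisque **198–200** (1991), 209–230.

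[Li] L. Lipshitz, *$D$-finite power series*, J. Algebra **122** (1989), 353–373.

[OA] OpenAI, *Monodromy and algebraic relations among periods*, preprint, December 2026.

[PW] J. Pila and A. J. Wilkie, *The rational points of a definable set*, Duke Math. J. **133** (2006), 591–616.
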